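# The condensation threshold of random k-SAT

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge3$ we determine exactly the satisfiable densities at which the number of solutions of random $k$-SAT is given by the replica symmetric formula of Monasson and Zecchina. The formula holds if and only if the cavity method's complexity functional at Parisi parameter 1 is nonnegative. This locates the condensation threshold for every $k$. For large $k$ the threshold is $2^k\log2-\frac32\log2+o_k(1)$, as predicted. The formula was previously known only up to the Gibbs uniqueness threshold, which is of order $(\log k)/k$.

## 1. Introduction

Fix $k\ge3$ and $\alpha>0$, and put $d=k\alpha$. The random formula $\Phi$ has $n$ variables and $\mathrm{Po}(\alpha n)$ independent uniform clauses, each on $k$ distinct variables. Let $Z(\Phi)$ be its number of satisfying assignments. Let $\alpha_{\rm sat}$ be the satisfiability threshold, which exists by [13, 15].

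### The prediction

An *input* is a number $x\in[0,1]$, thought of as the probability that a literal is false. For $y\in(0,1]$ and independent $N^\pm\sim\mathrm{Po}(d/2)$, define the *clause* $\psi$, the *star* $A$ and its *output* $f$ by
$$\psi=1-yx_1\cdots x_k,\qquad A^\pm=\prod_{e=1}^{N^\pm}\bigl(1-yx^\pm_{e,1}\cdots x^\pm_{e,k-1}\bigr),\qquad A=A^++A^-,\qquad f=\frac{A^+}{A}.$$
For independent inputs of law $\pi$, let $T_y\pi$ be the law of $f$, and let
$$B_y(\pi)=\mathbb E\log A-\alpha(k-1)\,\mathbb E\log\psi .$$
Hard constraints correspond to $y=1$. In that case we write $T$ and $B$, and restrict $\pi$ to the set $\mathcal M$ of laws with $\mathbb E|\log(1-x)|<\infty$. The *replica symmetric formula* [2] is the prediction $n^{-1}\log Z\to\min_{\mathcal M}B$.

A *refinement* $\rho$ of $\pi\in\mathcal M$ is the law of a pair $(\bar x,x)\in[0,1]^2$ with $\bar x\sim\pi$ and $\mathbb E[x\mid\bar x]=\bar x$. Set $y=1$ and give each input an independent pair. A bar denotes evaluation at the $\bar x$'s. Define
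$$I(U)=\mathbb E\Bigl[\frac U{\bar U}\log\frac U{\bar U}\Bigr],\qquad \Sigma(\rho)=\alpha(k-1)I(\psi)-I(A).$$
The functional $\Sigma$ is the complexity at Parisi parameter 1. Its sign is predicted to govern condensation [3, 4].

Call $\alpha$ **stable** if $B$ has a minimiser $\pi\in\mathcal M$ such that $\Sigma(\rho)\ge0$ for every refinement $\rho$ of $\pi$. Put
$$\alpha_{\rm cond}=\inf\{\alpha>0:\alpha\text{ is not stable}\}.$$

### Results

**Theorem 1.** Let $k\ge3$ and $0<\alpha<\alpha_{\rm sat}$. Then $B$ attains its minimum on $\mathcal M$, and $n^{-1}\log Z(\Phi)$ converges in probability to a constant. This constant equals $\min_{\mathcal M}B$ if $\alpha$ is stable, and is strictly smaller otherwise. No $\alpha>\alpha_{\rm sat}$ is stable.

Thus $\alpha_{\rm cond}$ is the largest $\alpha_0\le\alpha_{\rm sat}$ such that the replica symmetric formula holds throughout $(0,\alpha_0)$.

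**Theorem 2.** As $k\to\infty$,
$$\alpha_{\rm cond}=2^k\log2-\tfrac32\log2+o_k(1).$$
For large $k$ and all $\alpha<\alpha_{\rm cond}$, the limit $\pi_\alpha=\lim_\ell T^\ell\delta_{1/2}$ exists, and $n^{-1}\log Z(\Phi)\to B(\pi_\alpha)$ in probability.

We also identify the limit beyond condensation. For $y<1$ let $Z_y=\sum_\sigma(1-y)^{\#\{\text{clauses violated by }\sigma\}}$. The limit $F_y(\alpha)=\lim n^{-1}\mathbb E\log Z_y$ is given by the Mézard–Parisi formula (Section 2). Put $F_1=\lim_{y\uparrow1}F_y=\inf_{y<1}F_y$.

**Theorem 3.** For every $k\ge3$ and $\alpha<\alpha_{\rm sat}$, we have $n^{-1}\log Z(\Phi)\to F_1(\alpha)>0$ in probability. For $\alpha>\alpha_{\rm sat}$ we have $F_1(\alpha)=-\infty$.

We do not evaluate $\alpha_{\rm cond}$ numerically for small $k$, and we do not claim that the stable densities form an interval.

### Previous work

Chatterjee, Coja-Oghlan, Greenhill, Pfenninger, Rolvien, Zakharov and Zampetakis [1] proved the replica symmetric formula below the Gibbs uniqueness threshold, which is $\alpha=(2+o_k(1))(\log k)/k$. They built on work of Montanari and Shah on nearly satisfying assignments [5] and on the solution for $k=2$ [6].

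For large $k$ and soft constraints, Coja-Oghlan, Müller and Ravelomanana [7] obtained the formula conditionally on a decorrelation hypothesis, and proved that replica symmetry fails close to $\alpha_{\rm sat}$. Decorrelation and counting algorithms are known for $\alpha\le2^k/\mathrm{poly}(k)$ [8]. Abbe and Montanari [9] proved, under a quantitative satisfiability hypothesis, that $n^{-1}\log Z$ converges outside a countable set of densities. They did not identify the limit.

Exact condensation thresholds were known for symmetric models, in which the replica symmetric value equals the first moment bound [10, 11, 12]. Random $k$-SAT has this property at no positive density.

Our main external input is the Mézard–Parisi formula, proved by Panchenko [16] (see also [17]). It expresses the soft free energy as an infimum over hierarchies of unbounded depth. It does not say when depth zero suffices.

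### Method

Given a stable $\alpha$ with minimiser $\pi$, we keep each literal of the formula with probability $t$ and otherwise replace it by an input drawn from $\pi$. Replica symmetry is trivial at $t=0$. Convexity prevents the optimal hierarchy from jumping away from $\pi$ as $t$ grows (Proposition 8). Stability prevents it from moving away continuously (Proposition 9). Both arguments are uniform in the depth and as $y\to1$. A deletion argument then passes to hard constraints.

## 2. The Mézard–Parisi formula

A *trial* $S$ consists of a depth $r\ge0$, parameters $0=m_0<m_1<\dots<m_r<m_{r+1}=1$, and a function $x=x(\omega_0,\dots,\omega_r)\in[0,1]$ of independent uniform variables.

Let $X$ be a function of auxiliary randomness, such as $N^\pm$, and of independent copies of trials with the same parameters. Let $\mathcal F_l$ be generated by the auxiliary randomness and all coordinates $\omega_0,\dots,\omega_l$. Write $\mathbb E_l=\mathbb E[\,\cdot\mid\mathcal F_l]$ and $x^{(l)}=\mathbb E_lx$. Define
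$$[\![X]\!]_r=X,\qquad [\![X]\!]_{l-1}=\frac1{m_l}\log\mathbb E_{l-1}e^{m_l[\![X]\!]_l},\qquad [\![X]\!]=\mathbb E[\![X]\!]_0 .$$
These maps are monotone and convex. They commute with adding $\mathcal F_l$-measurable terms, and are additive over functions of disjoint sets of copies. By Jensen's inequality,
$$\mathbb E_lX\le[\![X]\!]_l\le\log\mathbb E_le^X,\qquad [\![\log U]\!]_l\ge\frac{\log\mathbb E_lU}{m_{l+1}}\quad(0<U\le1).\tag{2.1}$$

**Cascades.** Put independent uniform variables on the vertices of the tree with leaves $\gamma\in\mathbb N^r$, separately for each copy. Let $x(\gamma)$ be $x$ evaluated along the path to $\gamma$. Let $\langle\cdot\rangle$ average over independent leaves drawn from an independent Ruelle cascade with parameters $(m_l)$. All its weights are positive. By [22, Chapter 2],
$$[\![X]\!]=\mathbb E\log\langle e^{X(\gamma)}\rangle,\qquad \mathbb E\langle\mathbf 1\{\gamma\wedge\gamma'=l\}\rangle=m_{l+1}-m_l,\tag{2.2}$$
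where $\gamma\wedge\gamma'$ is the depth of the last common ancestor.

Put $Q_p^S(\gamma^1,\dots,\gamma^p)=\mathbb E\prod_ix(\gamma^i)$. These moments determine the law of the array $(x(\gamma))$. By the law of large numbers, they therefore determine the iterated conditional law of $x$ given $\mathcal F_{r-1},\dots,\mathcal F_0$. We identify trials with the same parameters and the same iterated law. For fixed $r$, iterated laws form a compact space.

A mixture of trials is chosen at level 0, so $Q_p^S$ is linear in $S$. A law $\pi$ is a trial depending only on $\omega_0$. We write $q_p=Q_p^\pi=\int x^p\,d\pi$.

**Tilts.** Define the mean-one martingale $W_c^X$ by
$$\log W_c^X=\sum_{l=1}^cm_l\bigl([\![X]\!]_l-[\![X]\!]_{l-1}\bigr)=\sum_{l<c}(m_{l+1}-m_l)\bigl([\![X]\!]_c-[\![X]\!]_l\bigr).\tag{2.3}$$
The *tilt by $X$* is the measure with density $W^X=W_r^X$. By induction on $l$, the difference $[\![X+Y]\!]_l-[\![X]\!]_l$ equals $[\![Y]\!]_l$ computed under this tilt. Hence tilting by $X$ and then by $Y$ is the same as tilting by $X+Y$. Also,
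$$\partial_s[\![X+sY]\!]\big|_{s=0}=\mathbb E\,W^XY=\mathbb E\frac{\langle e^XY\rangle}{\langle e^X\rangle}.\tag{2.4}$$
Let $T_yS$ be the trial given by the output $f$ of a star with inputs from $S$, under the tilt by $\log A$. In depth zero this is the earlier $T_y$.

**Mixed models.** Let $\nu$ be a finite measure on pairs $(\kappa,z)\in\{0,\dots,k\}\times[0,z_0]$, where $z_0<1$. Take a Poisson process of clauses with intensity $n\nu$. Each clause has $\kappa$ independent uniform literals and weight $1-z\mathbf 1\{\text{all false}\}$. Let $Z_\nu$ be the partition function. Put
$$\mathcal P_\nu(S)=[\![\log(A^++A^-)]\!]-\int(\kappa-1)[\![\log(1-zx_1\cdots x_\kappa)]\!]\,d\nu .$$
Here $A^\pm$ are products of factors $1-zx_1\cdots x_{\kappa-1}$ over independent Poisson processes of intensity $\kappa\nu/2$.

**Mézard–Parisi formula.** *The limit $F(\nu)=\lim n^{-1}\mathbb E\log Z_\nu$ exists and equals $\inf_S\mathcal P_\nu(S)$.*

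The lower bound is the general statement in [16, Theorem 2.1], which covers every bounded, permutation-invariant random $k$-ary clause. To apply it, pad each clause with dummy arguments in random positions. The trials of [16] are ours with $x=(1+Jh(\omega_1,\dots,\omega_r))/2$, where $J$ is a level-0 sign. Clauses that meet the new variable in a dummy position factor out by additivity. This turns the coefficient $k-1$ of [16] into $\kappa-1$.

The upper bound is the interpolation of [20, 21]. We recall it because we allow asymmetric trials. Use clause intensity $sn\nu$, and attach to every variable a star of intensity $(1-s)\kappa\nu/2$ evaluated at $\gamma$. Let $M_p$ be the fraction of literals that are false in all of $p$ replicas of this system. The $s$-derivative of its free energy is
$$-\sum_{p\ge1}\int\frac{z^p}p\,\mathbb E\langle M_p^\kappa-\kappa M_pQ_p^{\kappa-1}\rangle\,d\nu\le\sum_{p\ge1}\int\frac{z^p}p(\kappa-1)\,\mathbb E\langle Q_p^\kappa\rangle\,d\nu .$$
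By additivity, the right side is the second term of $\mathcal P_\nu(S)$, with its sign. At $s=0$ the free energy is the first term.

The choice $\nu=\alpha\delta_{(k,y)}$ gives $F_y(\alpha)$, since requiring distinct variables changes only $O(1)$ clauses in expectation. We write $\mathcal P_y$ for its functional. Note that $\mathcal P_y(\pi)=B_y(\pi)$.

## 3. The cut model

We will often remove a clause $e$ from a star. If $P_e$ is the product of its inputs, then
$$A=A_{-e}\,(1-yf_{-e}P_e),\tag{3.1}$$
where $f_{-e}=A^\pm_{-e}/A_{-e}$ according to the sign of $e$. In a sum over $e$, the Mecke formula lets us treat $(A_{-e},f_{-e})$ as a copy of $(A,f)$ independent of $e$.

For independent inputs $x_i\sim S_i$, define the multilinear form
$$\mathcal E(S_1,\dots,S_k)=[\![\log\psi]\!]=-\sum_{p\ge1}\frac{y^p}p\,\mathbb E\Bigl\langle\prod_iQ_p^{S_i}\Bigr\rangle .$$
For $u,v\ge0$ we will use the inequality
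$$D(u,v):=u^k-kuv^{k-1}+(k-1)v^k=(v-u)^2\sum_{j=0}^{k-2}(j+1)v^ju^{k-2-j}\ge0 .$$

Fix a law $\pi\ne\delta_0$, and let $0<t\le1$ and $y<1$. The *cut model* $\nu_{t,y}$ has clause density $\alpha/t$. Each of the $k$ slots of a clause is independently *live* with probability $t$. A live slot holds a literal. A *dead* slot holds an independent number drawn from $\pi$. Thus $\kappa$ is the number of live slots, and $z$ is $y$ times the product of the dead values.

Write $\mathcal P_{t,y}$ and $F(t,y)$ for its functional and free energy. Given $S$, put $R=tS+(1-t)\pi$. The star of the cut model is the ordinary star with inputs from $R$. Therefore
$$\begin{aligned}\mathcal P_{t,y}(S)&=[\![\log A]\!]-d\,\mathcal E(S,R^{k-1})+\tfrac\alpha t\,\mathcal E(R^k)\\&=\mathcal P_y(R)+\alpha\tfrac{1-t}t\bigl\{k\,\mathcal E(\pi,R^{k-1})-(k-1)\,\mathcal E(R^k)\bigr\},\end{aligned}\tag{3.2}$$
where powers denote repeated arguments. Since $D(q_p,Q_p^R)\ge0$, the braces are at least $\mathcal E(\pi^k)$. Hence
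$$\mathcal P_{t,y}(S)-\mathcal P_{t,y}(\pi)\ge\mathcal P_y(R)-B_y(\pi).\tag{3.3}$$

Call $S$ *critical* for $(t,y)$ if $S=T_yR$ and $\partial\mathcal P_{t,y}/\partial m_l=0$ for $1\le l\le r$.

**Lemma 4.**
(a) For $t,y<1$, the infimum of $\mathcal P_{t,y}$ over critical trials is $F(t,y)$.
(b) For $y\le1$, every minimiser of $B_y$ is a fixed point of $T_y$.

*Proof.* (a) Fix $r$ and allow $0\le m_1\le\dots\le m_r\le1$, where $m_l=0$ means ordinary expectation. The functional is continuous on this compact set of parameters and iterated laws, so it has a minimiser.

Merge levels with equal parameters, and absorb those with $m_l=0$ into level 0. If $m_r=1$, drop level $r$ and replace $x$ by $x^{(r-1)}$. This preserves the value because $A$ and $\psi$ are multi-affine. We obtain a trial $S$ that is optimal for its depth, so its $m$-derivatives vanish.

Now differentiate the first line of (3.2) along $S+\varepsilon(S'-S)$. By (3.1), the star contributes $d(k-1)t\,\mathcal E(T_yR,S'-S,R^{k-2})$. The other two terms contribute $-d(k-1)t\,\mathcal E(S,S'-S,R^{k-2})$. For $S'=T_yR$ the total is
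$$-d(k-1)t\sum_p\frac{y^p}p\,\mathbb E\bigl\langle(Q_p^{S'}-Q_p^S)^2(Q_p^R)^{k-2}\bigr\rangle .$$
This must be nonnegative, and $Q_p^R\ge(1-t)q_p>0$. So $S'=S$. Finally let $r\to\infty$.

(b) The same computation applies with $t=1$ and $r=0$, provided the minimiser is not $\delta_0$. For $y=1$ all terms are integrable, and $T\mathcal M\subset\mathcal M$ because $1-f\ge A^-/2$. The law $\delta_0$ is not a minimiser, because Jensen's inequality gives
$$B_y(\delta_{1/2})\le\log2-dy2^{-k}-\alpha(k-1)\log(1-y2^{-k})<\log2=B_y(\delta_0).\qquad\square$$

The next lemma supplies the uniformity in $y$ and in the depth.

**Lemma 5.** There is $\eta=\eta(d)>0$ with the following property. Suppose that $\pi=T_{y'}\pi$, that $S=T_y(tS+(1-t)\pi)$, and that $m_{b+1}\ge\frac12$. Suppose that $\mathbb P(x^{(b)}>1-\delta)\le\eta$ under both $S$ and $\pi$. Then, under both,
$$\mathbb E(1-x^{(b)})^{-p}\le C(d,p,\delta)\qquad\text{for every }p>0.$$
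The value 1 is allowed for $y$ or $y'$ when the corresponding trial is a law in $\mathcal M$.

*Proof.* Put $L=-[\![\log(1-x)]\!]_b$. By (2.1), $L$ lies between $-\log(1-x^{(b)})$ and twice that quantity. So $\mathbb P(L>u_0)\le\eta$ for $u_0=1+2\log(1/\delta)$. It suffices to bound all exponential moments of $L$.

In the star with inputs from $R$, let $X=[\![\log A]\!]_b$ and $X^\pm=[\![\log A^\pm]\!]_b$. The quantity $\exp(\frac12[\![\log U]\!]_b)$ is an iterated norm of $\sqrt U$, with exponents $2m_l\ge1$. It is therefore subadditive in $U$, and
$$\max(X^+,X^-)\le X\le\log4+\max(X^+,X^-).$$
Under the tilt, the output has $L=X-X^-$. If this exceeds $u>\log4$, then $e^X\le4e^{X^+}$ and $-X^-\ge u-\log4$. The arrays $X^+$ and $X^-$ are independent, so (2.4) gives
$$\mathbb P_S(L>u)\le4\,\mathbb E\frac{\langle e^{X^+}\mathbf 1\{-X^-\ge u-\log4\}\rangle}{\langle e^{X^+}\rangle}=4\,\mathbb P(-X^-\ge u-\log4).$$
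For $u\le\log4$ the resulting bound is trivial.

By monotonicity and additivity, $-X^-\le\sum_{e\le N^-}Y_e$, where each $Y_e$ is the minimum of two independent copies of $L$ under $R$. Here we use $k\ge3$. Put $M_s(v)=\mathbb Ee^{s\min(Y,v)}$. Markov's inequality yields
$$\mathbb P_S(L>u)\le4^{1+s}e^{dM_s(v)/2}e^{-su}\qquad(0\le u\le v\le\infty).\tag{3.4}$$

Choose $K$ with $256e^{3d-K}\le\frac12$, and then $\eta$ with $e^\eta+\eta e^K\le2$. Set $s=\eta/u_0$, so that $M_s(K/s)\le2$. We claim that $\mathbb P(L>u)\le16e^{3d/2-su}$ for all $u$. Run the following argument first for $\pi$, with $t=1$, and then for $S$.

If $M_s(v)=3$ for some $v$, then by (3.4) the claimed bound holds under $R$ for $u\le v$. This gives the contradiction
$$M_s(v)\le2+\int_{K/s}^vse^{su}\cdot256e^{3d-2su}\,du\le\tfrac52 .$$
Since $M_s$ is continuous, $M_s(\infty)\le3$, and the claim follows.

Finally, a tail of order $e^{-su}$ for $L$ bounds $M_{3s/2}(\infty)$. By (3.4), the tail is then of order $e^{-3su/2}$. Iterating proves the lemma. $\square$

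In particular, a fixed point $\pi=T\pi\in\mathcal M$ is symmetric about $\frac12$, lives on $(0,1)$, and gives all moments to $1/(1-x)$. We also record that, since $\log\frac{1-yP}{1-P}\le\frac{1-y}{1-P}$,
$$|B_y(\pi')-B(\pi')|\le C(1-y)\,\mathbb E_{\pi'}(1-x)^{-1}.\tag{3.5}$$

## 4. Refinements of a fixed point

In this section $\pi=T\pi\in\mathcal M$. For a refinement $\rho$, let $I_j$ be $I(\psi)$ when only $j$ inputs are refined, the others having $x=\bar x$. Put $\Gamma(\rho)=(k-1)I_k-kI_{k-1}$.

**Lemma 6.** $\Gamma(\rho)\ge\bigl(\mathbb E(x-\bar x)^2\bigr)^2(\mathbb Ex^2)^{k-2}$.

*Proof.* We use the expansions
$$(1-P)\log(1-P)=-P+\sum_{p\ge2}\frac{P^p}{p(p-1)},\qquad\frac1{1-\bar P}=\sum_{i\ge0}\bar P^i.\tag{4.1}$$
With $b_{ip}=\mathbb E\bar x^ix^p$, they give
$$I_j=\mathbb E\frac{\psi\log\psi-\bar\psi\log\bar\psi}{\bar\psi}=\sum_{i\ge0,\,p\ge2}\frac{b_{ip}^j\,q_{i+p}^{k-j}-q_{i+p}^k}{p(p-1)} .$$
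Hence $\Gamma=\sum_{i,p}D(q_{i+p},b_{ip})/(p(p-1))$. Keep only the term $i=0$, $p=2$. $\square$

**Trees.** Start with a star and replace each input by the output of a new star. Continue for $\ell$ generations in all. The remaining inputs are the *leaves*. Let $f$ be the output at the root, and let $\mathcal Z$ be the product of $A$ over all stars.

Equivalently, $\mathcal Z$ is a sum over assignments of a spin $\pm$ to each star. A star with spin $\pm$ has weight $A^\pm$, and an input fed by another star is read as the indicator that this star has spin $+$. So $\mathcal Z$ and $f\mathcal Z$ are multi-affine in the leaves, and $\mathcal Z$ is nonincreasing in each. Taking all spins to be $-$ gives the lower bound in
$$\prod(1-x)\le\mathcal Z\le2^{\#\text{stars}},\tag{4.2}$$
where the product is over all numerical inputs.

For a leaf $i$, let the superscripts $0$ and $1$ denote the substitutions $x_i=0$ and $x_i=1$. Put $J_i=|f^1-f^0|$ and $\chi_i=\mathcal Z^0/\mathcal Z^1$. Neither depends on $x_i$. If $i'$ is another input of the same clause, then $1\le\chi_i\le1/(1-x_{i'})$. As a function of $x_i$, the output satisfies
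$$\frac{|f(u)-f(u')|}{|u-u'|}=J_i\frac{\mathcal Z^0\mathcal Z^1}{\mathcal Z(u)\mathcal Z(u')}\in[J_i/\chi_i,\;J_i\chi_i].\tag{4.3}$$
Let $\Theta_\ell=\mathbb E\sum_iJ_i^2\chi_i^3$, computed with $y=1$ and independent leaves of law $\pi$. The next lemma says that nonnegative complexity implies the Kesten–Stigum bound.

**Lemma 7.** If $\Sigma\ge0$ on all refinements of $\pi$, then $t^\ell\Theta_\ell\to0$ for every $t\in[0,1)$.

*Proof.* For functions $u,v\ge0$ on $(0,1)$, define
$$(Kv)(f)=\mathbb E\Bigl[\sum_i(\partial_if)^2v(x_i)\Bigm|f\Bigr]\ \text{ on a star},\qquad\beta(u,v)=\mathbb E\,u(x_1)v(x_2)(\partial_1\partial_2\log\psi)^2 .$$
We have $\partial_1\partial_2\log\psi=-x_3\cdots x_k/\psi^2$ and $1-x_3\le\psi\le1$. Hence
$$c\,\mathbb Eu\,\mathbb Ev\le\beta(u,v)\le C\,\mathbb Eu\,\mathbb Ev\tag{4.4}$$
for constants $c,C>0$.

Let $v$ be bounded, with compact support in $(0,1)$. Refine $\pi$ by $x=\bar x\pm\sqrt{\varepsilon v(\bar x)}$, with a fair sign. For a nonnegative multi-affine $U$, Taylor expansion gives
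$$I(U)=(\text{single-input terms})+\frac{\varepsilon^2}2\,\mathbb E\sum_{i<j}v(\bar x_i)v(\bar x_j)(\partial_i\partial_j\log\bar U)^2+O(\varepsilon^3).$$
The single-input terms are those obtained by refining one input at a time. For the pair terms, put $w=1+a\xi_1+b\xi_2+c\xi_1\xi_2$. The coefficient of $\xi_1^2\xi_2^2$ in $w\log w$ is $(c-ab)^2/2$. For the remainder, note that $U/\bar U$ is an average of products $\prod_i(1+\sqrt\varepsilon s_i)$ with bounded $s_i$. With $N$ inputs the remainder is therefore at most $C^N\varepsilon^3$, which is integrable.

Now apply (3.1) and $T\pi=\pi$. The single-input terms cancel in $\Sigma$, since $d(k-1)=\alpha(k-1)k$. In the star, pairs within one clause contribute $d\binom{k-1}2\beta(v,v)$ to the pair sum. Pairs in different clauses contribute $\frac12d(k-1)\beta(v,Kv)$, by the chain rule. In $\psi$ the pair sum is $\binom k2\beta(v,v)$. Hence
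$$\Sigma=\frac{d(k-1)}4\varepsilon^2\bigl(\beta(v,v)-\beta(v,Kv)\bigr)+O(\varepsilon^3).$$
So $\beta(v,Kv)\le\beta(v,v)$. Monotone convergence extends this to all $v\ge0$.

Let $G_\ell=\mathbb E\sum_i(\partial_if)^2$ on the tree of depth $\ell$. It is finite by (4.3), and equals $\mathbb EK^\ell1$ by the chain rule. For $\theta<1$ put $v=\sum_{\ell\le N}\theta^\ell K^\ell1$. Then $v\le1+\theta Kv$, so $(1-\theta)\beta(v,v)\le\beta(v,1)$. By (4.4), $\mathbb Ev$ is bounded independently of $N$. Thus $G_\ell=O(\theta^{-\ell})$ for every $\theta<1$.

Finally, $J_i\le1$ and (4.3) give $J_i^2\chi_i^3\le|\partial_if|^{2(1-\epsilon)}\chi_i^5$. By Hölder's inequality, $\Theta_\ell\le C_\epsilon G_\ell^{1-\epsilon}(dk)^{\epsilon\ell}$. Take $\epsilon$ small and $\theta$ close to 1. $\square$

## 5. Near-optimal trials are replica symmetric

In this section $\alpha$ is stable and $\pi$ is a minimiser witnessing this. By Lemma 4, $\pi=T\pi$. We consider sequences $y_j\uparrow1$ and $t_j\to t\in[0,1)$, with trials $S_j$ critical for $(t_j,y_j)$. Their depths are arbitrary. We usually suppress $j$.

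The first proposition adapts the argument for differentiability of the Parisi formula [24].

**Proposition 8.** Suppose $t>0$. Suppose that $\mathcal P_{t_j,y_j}(S_j)$ and $\mathcal P_{t_j,y_j}(\pi)$ are both $F(t_j,y_j)+o(1)$. Then
$$\mathbb E\langle(Q_p^{S_j}-q_p)^2\rangle\to0\qquad\text{for every }p.\tag{5.1}$$

*Proof.* Perturb the strength of each clause to $z+s\dot z$, where $|s|\le\frac12$ and
$$\dot z=z(1-x_k)\,c_1c_2\,\mathbf 1\{\text{slots }3,\dots,k\text{ are dead}\}.$$
Here $x_k$ is the value in slot $k$. We set $c_i=1-t_j$ if slot $i$ is live, and $c_i=-t_j$ otherwise. Write $F^s$ and $\mathcal P^s$ for the perturbed free energy and functional.

Since $|\dot z|\le z(1-z)$, the first two $s$-derivatives of $\log(1-(z+s\dot z)w)$ are bounded by 4 for all $w\in[0,1]$. Hence $F^s+Cs^2$ is convex. By (2.2), also $|\partial_s^2\mathcal P^s(S)|\le C$. The constant $C$ does not depend on $j$ or $S$. Therefore
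$$2F^0\le\mathcal P^s(S)+\mathcal P^{-s}(\pi)+2Cs^2\le2F^0+o(1)+s\bigl(\dot{\mathcal P}(S)-\dot{\mathcal P}(\pi)\bigr)+3Cs^2,$$
where the dot denotes $\partial_s$ at $s=0$. It follows that $\dot{\mathcal P}(S)-\dot{\mathcal P}(\pi)\to0$.

By (3.1),
$$\dot{\mathcal P}(S)=-\sum_p\int\dot z\,z^{p-1}\,\mathbb E\bigl\langle\kappa\,Q_p^{T_yR}(Q_p^S)^{\kappa-1}-(\kappa-1)(Q_p^S)^\kappa\bigr\rangle\,d\nu .$$
For critical $S$, the expression in angle brackets is $(Q_p^S)^\kappa$. Averaging over slot 1 or slot 2 produces a factor $t_j(1-t_j)(Q_p^S-q_p)$. Thus
$$\dot{\mathcal P}(S)=-\alpha t_j(1-t_j)^k\sum_py^p\,q_p^{k-3}(q_p-q_{p+1})\,\mathbb E\langle(Q_p^S-q_p)^2\rangle .$$
For the trial $\pi$, the same calculation leaves only the error caused by $T_y\pi\ne\pi$:
$$|\dot{\mathcal P}(\pi)|\le C\sum_p(q_p-q_{p+1})\,|Q_p^{T_y\pi}-q_p|.$$
This tends to zero because $T_y\pi\to\pi$. Since $q_p>q_{p+1}>0$, (5.1) follows. $\square$

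**Proposition 9.** Suppose that $t=0$, or that $t>0$ and (5.1) holds. Then for all large $j$ the trial $S_j$ is a law, meaning that $x=x^{(0)}$. Moreover, $\mathbb E(1-x)^{-1}$ stays bounded.

*Proof.* Put $V=\mathbb E(x-x^{(0)})^2$. Steps 1–3 show that $V\to0$ when $t>0$. Step 4 shows that $V=0$.

**Step 1: the middle levels.** Choose $\varepsilon=\varepsilon_j\to0$ so slowly that $\mathbb E\langle(Q_2-q_2)^2\rangle=o(\varepsilon)$. Let
$$a=\max\{l:m_l\le\varepsilon\},\qquad b=\max\{l:m_l<1-\varepsilon\}.$$
When $\gamma\wedge\gamma'=l$, we have $Q_2=\mathbb E(x^{(l)})^2$, which is nondecreasing in $l$. By (2.2), the events $\gamma\wedge\gamma'\le a$ and $\gamma\wedge\gamma'\ge b$ each have probability greater than $\varepsilon$. Hence $\mathbb E(x^{(a)})^2\ge q_2-o(1)$ and $\mathbb E(x^{(b)})^2\le q_2+o(1)$. So
$$\mathbb E(x^{(b)}-x^{(a)})^2\to0 .$$

With probability $1-O(p^2\varepsilon)$, all pairs among $p$ sampled leaves meet at depths in $[a,b]$. On this event,
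$$Q_p=\mathbb E\prod_ix^{(b)}(\gamma^i)=\mathbb E(x^{(a)})^p+o(1).$$
By (5.1), both $x^{(a)}$ and $x^{(b)}$ therefore converge in law to $\pi$. Lemma 5 now bounds all moments of $1/(1-x^{(b)})$. Jensen's inequality extends these bounds to lower levels.

We will use the following observation.

$(*)$ *Let $c\ge a$ and let $X_*$ be $\mathcal F_a$-measurable. Suppose $Y=[\![X]\!]_c-X_*\to0$ in probability. Suppose that all exponential moments of $|[\![X]\!]_c|$ and $|X_*|$ stay bounded. Then $W_c^X\to1$ in every $L^p$.*

To see this, note that (2.1) bounds the exponential moments of $|[\![X]\!]_l|$ uniformly in $l\le c$. By (2.3) and convexity, the same holds for $|\log W_c^X|$. The terms $l<a$ in (2.3) have total weight at most $\varepsilon$. For $a\le l\le c$, the difference $[\![X]\!]_l-X_*$ lies between $\mathbb E_lY$ and $\mathbb E_le^Y-1$. It thus tends to zero in $L^1$, uniformly in $l$. This proves $(*)$.

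**Step 2: the top levels.** We claim that $\mathbb E(x-x^{(b)})^2\to0$. Otherwise, along a subsequence, $b<r$ and $(x^{(b)},x)$ converges in law to a refinement of $\pi$ with $\mathbb E(x-\bar x)^2>0$. Since $t>0$, the corresponding limit $\rho$ under $R$ has the same property.

Multiply all $m_l$ with $l>b$ by $\lambda$, and differentiate (3.2) at $\lambda=1$. The result is zero by criticality. We now compute its limit.

Let $U\le1$ be $A/2$ or one of the clauses in the second line of (3.2). Put $\bar U=\mathbb E_bU=U(x^{(b)})$. By Step 1, its negative moments are bounded. Define
$$\phi(\lambda)=[\![\lambda\log U]\!]_b,\qquad g(\lambda)=\log\mathbb E_bU^\lambda .$$
The rescaling changes $[\![\log U]\!]_b$ to $\phi(\lambda)/\lambda$. By (2.4), the derivative of $[\![\log U]\!]$ is therefore
$$\mathbb E\,W_b^{\log U}\bigl(\phi'(1)-\phi(1)\bigr).$$

By (2.1), $g/(1-\varepsilon)\le\phi\le g$. Hence $(*)$ applies with $X_*=\log U(x^{(a)})$, and $W_b^{\log U}\to1$. For $\lambda\in[\frac12,2]$ we have $\mathbb E_bU^\lambda\ge\bar U^2$, so $|g|+|g''|\le C\bar U^{-2}$. Since $\phi$ is convex, comparing difference quotients with step $\sqrt\varepsilon$ gives
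$$\phi'(1)-\phi(1)=g'(1)-g(1)+O(\sqrt\varepsilon\,\bar U^{-2})=\mathbb E_b\Bigl[\frac U{\bar U}\log\frac U{\bar U}\Bigr]+O(\sqrt\varepsilon\,\bar U^{-2}).$$
By uniform integrability, the derivative of $[\![\log U]\!]$ tends to $I(U)$ for the limiting inputs. So (3.2) yields
$$0=-\Sigma(\rho)-\alpha\frac{1-t}t\,\Gamma(\rho).$$
But $\Sigma(\rho)\ge0$ by stability, and $\Gamma(\rho)>0$ by Lemma 6. This contradiction proves the claim.

Consequently $\mathbb E(x-x^{(a)})^2\to0$, and $x\to\pi$ in law. Lemma 5 at level $r$ bounds all moments of $1/(1-x)$.

**Step 3: the bottom levels.** Fix $\ell$ and build the tree of depth $\ell$, but let each slot die with probability $1-t_j$. A dead slot holds a level-0 value from $\pi$ and has no descendants. The live leaves hold independent copies of $S$.

Let $W=W^{\log\mathcal Z}$. Tilts compose and $S=T_yR$. So, by induction on $\ell$, the root output $f$ under $W$ is a copy of $S$. Hence
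$$V\le\mathbb E\,W(f-f_*)^2\qquad\text{for every $\mathcal F_0$-measurable }f_*.\tag{5.2}$$

From now on we condition on the shape of the tree. All moment bounds below have the form $C^{\text{size}}$, and the size has all exponential moments uniformly in $j$. So limits can be averaged over shapes. A dead value can be viewed as the output of a full subtree with leaves from $\pi$, and a leaf of the full tree survives with probability $t_j^\ell$. Thus the average of $\sum_iJ_i^2\chi_i^3$ over live leaves tends to $t^\ell\Theta_\ell$.

By (4.2) and $(*)$ with $c=r$, we have $W\to1$ in every $L^p$. In (5.2), let $f_*$ be the mean of $f$ over the live leaves. The output is monotone in each leaf, so its oscillation in $x_i$ is $J_i$. The Efron–Stein inequality gives $\limsup V\le t^\ell\Theta_\ell$. By Lemma 7, $V\to0$.

If $t=0$, the same conclusions are immediate. With probability $1-O(t_j)$, all slots of the star defining $T_yR$ are dead. So $V\to0$ and $x\to\pi$ in law. Lemma 5 applies at level $r$, and $(*)$ applies with $a=0$.

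**Step 4: contraction.** This step is in the spirit of robust non-reconstruction [25]. Fix $\ell$ with $t^\ell\Theta_\ell<1$. Put $\xi_i=x_i-x_i^{(0)}$, so that $\mathbb E\xi_i^2=V$. Changing one live leaf at a time gives
$$f(x)-f(x^{(0)})=\sum_i\xi_ig_i .$$
Here $g_i$ is a divided difference at a hybrid of $x$ and $x^{(0)}$. Use (5.2) with $f_*=f(x^{(0)})$, and expand the square.

For $i\ne i'$, the variables $\xi_i$ and $\xi_{i'}$ are independent and centred given $\mathcal F_0$. So we may subtract the $\mathcal F_0$-measurable quantity $(\partial_if\,\partial_{i'}f)(x^{(0)})$ from $Wg_ig_{i'}$. Cauchy–Schwarz then gives
$$|\mathbb E\,\xi_i\xi_{i'}Wg_ig_{i'}|\le V\,\bigl\|Wg_ig_{i'}-(\partial_if\,\partial_{i'}f)(x^{(0)})\bigr\|_2=o(1)\,V .$$

For a diagonal term, let $W^{(i)}=W^{\log\mathcal Z^1}$, where leaf $i$ is set to 1. Since $\mathcal Z^1\le\mathcal Z\le\chi_i\mathcal Z^1$, formula (2.3) gives $W\le\chi_iW^{(i)}$. By $(*)$, $W^{(i)}\to1$ in every $L^p$. By (4.3), $|g_i|\le\tilde J_i\tilde\chi_i$, where tildes denote evaluation at the hybrid point. None of these bounds depends on leaf $i$. Therefore
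$$\mathbb E\,W\xi_i^2g_i^2\le V\,\mathbb E\bigl[\chi_iW^{(i)}\tilde J_i^2\tilde\chi_i^2\bigr].$$

Summing over leaves and averaging over shapes gives $V\le(t^\ell\Theta_\ell+o(1))V$. Hence $V=0$ for large $j$. $\square$

## 6. The criterion for $F_1$

**Proposition 10.** If $\alpha$ is stable, then $F_1(\alpha)=\min_{\mathcal M}B$.

*Proof.* Let $\pi$ witness stability. Since $F_y(\alpha)\le B_y(\pi)$, we have $F_1(\alpha)\le B(\pi)$.

Put $\Delta(t,y)=\mathcal P_{t,y}(\pi)-F(t,y)\ge0$. Clauses with $\kappa=0$ cancel in $\Delta$. The rest of $\nu_{t,y}$ is continuous in $t$ in total variation. As $t\to0$ it converges to a model with only unary clauses, for which functional and free energy agree. So for fixed $y$, the function $\Delta(\cdot,y)$ is continuous and tends to zero at $t=0$.

Fix $\tau\in(0,1)$. We claim that $\Delta(\tau,y)\to0$ as $y\to1$. Otherwise the intermediate value theorem provides $y_j\uparrow1$ and $t_j\le\tau$ with
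$$\Delta(t_j,y_j)=\sqrt{1-y_j}.$$
We may assume that $t_j$ converges. By Lemma 4, choose critical trials $S_j$ whose values are within $\frac12\sqrt{1-y_j}$ of $F(t_j,y_j)$.

By Propositions 8 and 9, the $S_j$ are eventually laws with bounded $\mathbb E(1-x)^{-1}$. So are the mixtures $R_j$. Now (3.3), (3.5) and the minimality of $\pi$ give
$$-\tfrac12\sqrt{1-y_j}\ \ge\ \mathcal P_{t_j,y_j}(S_j)-\mathcal P_{t_j,y_j}(\pi)\ \ge\ B_{y_j}(R_j)-B_{y_j}(\pi)\ \ge\ -C(1-y_j).$$
This is impossible for large $j$, which proves the claim.

Deleting all clauses with a dead slot shows that $F(\tau,y)\le F_y(\alpha\tau^{k-1})$. The claim and (3.2) therefore give
$$F_1(\alpha\tau^{k-1})\ge B(\pi)+\alpha\frac{1-\tau}\tau\,\mathbb E\log(1-x_1\cdots x_k).$$
The function $F_1$ is an infimum of continuous functions, so it is upper semicontinuous. Letting $\tau\uparrow1$ gives $F_1(\alpha)\ge B(\pi)$. $\square$

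**Proposition 11.** Let $\alpha<\alpha_{\rm sat}$. Then $B$ attains its minimum on $\mathcal M$. If $\alpha$ is not stable, then $F_1(\alpha)<\min_{\mathcal M}B$.

*Proof.* Choose $\alpha'\in(\alpha,\alpha_{\rm sat})$, so that $F_y(\alpha')\ge0$. Put $\theta=(\alpha/\alpha')^{1/(k-1)}$. For $y<1$, let $\pi_y$ minimise $B_y$ at density $\alpha$.

At density $\alpha'$, use the trial $\theta\pi_y+(1-\theta)\delta_0$. Its star has the same law as the star of $\pi_y$ at density $\alpha$, and its clause term is multiplied by $\theta$. Since $B_y(\pi_y)\le\log2$, we get
$$0\le F_y(\alpha')\le\log2+(1-\theta)\alpha(k-1)\,\mathbb E_{\pi_y}\log(1-yx_1\cdots x_k).$$
So a subsequential weak limit $\pi$ of $\pi_y$, as $y\to1$, has no atom at 1. By Lemmas 4(b) and 5, the moments of $1/(1-x)$ are bounded along this subsequence. Hence $\pi\in\mathcal M$ and $B_y(\pi_y)\to B(\pi)$. For any $\pi'\in\mathcal M$, we then have $B(\pi')=\lim B_y(\pi')\ge B(\pi)$.

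If $\alpha$ is not stable, some refinement $\rho$ of $\pi$ has $\Sigma(\rho)<0$. Use it as a depth-one trial, with $\bar x$ drawn at level 0 and with parameter $m$. Letting $y\to1$ by monotone convergence gives
$$F_1(\alpha)\le p(m):=\frac1m\Bigl(\mathbb E\log\mathbb E_0A^m-\alpha(k-1)\,\mathbb E\log\mathbb E_0\psi^m\Bigr).$$
Each logarithm is integrable and convex in $m$, so we may differentiate under the expectation. We find $p(1)=B(\pi)$ and $p'(1^-)=-\Sigma(\rho)>0$. So $p(m)<B(\pi)$ for some $m<1$. $\square$

Theorem 1 follows from Propositions 10 and 11 together with Theorem 3, which we prove next.

## 7. Hard constraints: proof of Theorem 3

**Continuity.** We first show that $F_y$ is concave as a function of $\alpha^{-1/(k-1)}$. Suppose that $\theta_1+\theta_2=1$ and $\alpha^{-1/(k-1)}=\sum_i\theta_i\alpha_i^{-1/(k-1)}$. As in [20, 23], interpolate from two separate systems, of sizes $\theta_in$ and densities $\alpha_i$, to one system of density $\alpha$. Let $M_{p,i}$ be $M_p$ computed within block $i$. The derivative of the free energy is
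$$\sum_p\frac{y^p}p\,\mathbb E\Bigl\langle\sum_i\theta_i\alpha_iM_{p,i}^k-\alpha\Bigl(\sum_i\theta_iM_{p,i}\Bigr)^k\Bigr\rangle .$$
This is nonnegative by Hölder's inequality, which proves concavity. The limit $F_1$ is concave in the same variable. So it is continuous in the interior of the interval on which it is finite.

**Reduction.** The variance of $\log Z_y$ is $O(n)$, and $Z\le Z_y$. So whenever $F_1(\alpha)$ is finite, $n^{-1}\log Z\le F_1(\alpha)+o(1)$ with high probability. Also $F_1\ge0$ below $\alpha_{\rm sat}$. We will show that, if $\alpha<\alpha'$ and $F_1(\alpha')>-\infty$, then at density $\alpha$,
$$\liminf n^{-1}\,\mathbb E\log(1\vee Z)\ge F_1(\alpha')>0.\tag{7.1}$$
Letting $\alpha'\downarrow\alpha$ then gives $n^{-1}\log Z\to F_1(\alpha)>0$ in probability. In particular $\alpha\le\alpha_{\rm sat}$. Both assertions of Theorem 3 follow.

The proof of (7.1) is a counting version of the deletion argument for satisfiability due to Carenini and OpenAI [15, 18, 19].

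Let clauses arrive at rate 1. Write $\Phi_s$ for the formula at time $s$, and put $M=\alpha'n$. An *$r$-solution* marks exactly $r$ variables as wild and assigns the others, so that every clause has a true literal. Both literals of a wild variable count as true. Let $N_r$ count $r$-solutions.

Let $\Phi-v$ be $\Phi$ without the variable $v$ and its clauses. Put
$$h_r(s)=\log\bigl(1\vee N_r(\Phi_s)\bigr),\qquad h_r^v(s)=\log\bigl(1\vee N_r(\Phi_s-v)\bigr).$$

**Lemma 12.** Uniformly in $r$, $v$ and $1\le g\le M$,
$$\int_0^{M-g}\mathbb E\bigl(h_r^v(s+g)-h_r(s)-g\bigr)_+\,ds\le Cn\,g^{-1/3}.$$

*Proof.* Let $\mathcal A$ be any set of assignments of the variables other than $v$, with wild variables allowed. Let $\theta>0$ and $1\le h\le n$. We first show that
$$\begin{aligned}&\mathbb P(\text{a random $(k-1)$-clause leaves fewer than $\theta$ members of }\mathcal A)\\&\qquad\le\mathbb P(\text{the clauses avoiding $v$ that arrive in time $h$ leave fewer than }k\theta)+Ch^{-2}.\end{aligned}\tag{7.2}$$

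Call a literal *bad* if fewer than $\theta$ members satisfy it. If a literal and its negation are both bad, then $|\mathcal A|<2\theta$ and (7.2) is trivial. Otherwise let $j$ be the number of bad literals. The left side is at most the probability $p$ that all $k-1$ literals are bad, and $p\le\min\{\frac14,(j/(n-1))^2\}$.

If $j<k+8n/h$, then $p\le Ch^{-2}$. If not, a full clause avoiding $v$ is entirely bad with probability $p(j-k+1)/(2(n-k))\ge4p/h$. Such a clause arrives in time $h$ with probability at least $1-e^{-2p}\ge p$, and it leaves fewer than $k\theta$ members. This proves (7.2).

Now condition on the arrival times, and the signs of $v$, of the $L\sim\mathrm{Po}(k\alpha')$ clauses of $\Phi_M$ that contain $v$. The case $L=0$ contributes nothing. Fix $w\in(0,n\log3)$. Let $\tau$ be the first time at which $N_r(\Phi_s-v)<k^Le^w$. Let $p_s$ be the conditional probability, given $\Phi_s-v$, that $\tau\le s+Lh$.

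Suppose $h_r(s)<w$. Then for each of the two values of $v$, the shortened clauses leave fewer than $e^w$ of the $r$-solutions of $\Phi_s-v$. The two families of shortened clauses are independent. Replace their clauses one at a time using (7.2). Given all clauses avoiding $v$, we obtain
$$\mathbb P(h_r(s)<w)\le(p_s+CLh^{-2})^2\le2p_s^2+CL^2h^{-4}.$$

Consider the times $s$ with $\min(\tau,M)-s\in[G,2G)$, where $G=2^ig\le M$, and take $h=G^{1/3}$. These times have measure at most $G$. Disjoint blocks of length $Lh$ are independent, so
$$p_s\,\mathbb P(\tau\ge s+G\mid\Phi_s-v)\le p_s(1-p_s)^{\lfloor G/(Lh)\rfloor}\le Lh/G .$$
Moreover, $\int\mathbb E\,p_s\mathbf 1\{\tau>s\}\,ds\le Lh$. So the expected measure of these times at which $h_r(s)<w$ is at most
$$CL^2\bigl(h^2/G+G/h^4\bigr)=2CL^2G^{-1/3}.$$

Summing over $G$ and integrating over $w$ gives
$$\int_0^{M-g}\mathbb E\bigl(h_r^v(s+g)-h_r(s)-L\log k\bigr)_+\,ds\le Cn\,g^{-1/3}.$$
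The lemma follows because $\mathbb E(L\log k-g)_+\le C/g$. $\square$

*Proof of (7.1).* Put $\delta_v=(h_r^v(s+g)-h_r(s)-g)_+$ and $\delta=\frac2{r+1}\sum_v\delta_v$. At most $(r+1)/2$ variables have $\delta_v>\delta$. So each $(r+1)$-solution has at least $(r+1)/2$ wild variables with $\delta_v\le\delta$. The $(r+1)$-solutions in which $v$ is wild are the $r$-solutions of $\Phi-v$. Double counting gives
$$h_{r+1}(s+g)\le h_r(s)+g+\delta+\log\frac{2n}{r+1}.$$

Take $g_r=(n/(r+1))^{3/4}$, $s_0=\alpha n$ and $s_{r+1}=s_r+g_r$. Let $H_r$ be the average of $\mathbb Eh_r(s)$ over $s\in[s_r,\,s_r+(\alpha'-\alpha)n/2]$. For $r\le\epsilon n$ we have $s_r-s_0\le4\epsilon^{1/4}n$. So for small $\epsilon$ these intervals lie in $[0,M]$. Lemma 12 gives $H_{r+1}\le H_r+Cg_r$. With $r=\lfloor\epsilon n\rfloor$, monotonicity in $s$ yields
$$\mathbb Eh_r(M)\le\mathbb Eh_0(\alpha n)+C\epsilon^{1/4}n.\tag{7.3}$$

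Let $N$ be the number of assignments violating at most $r$ clauses of $\Phi_M$. Then
$$N(1-y)^{\epsilon n}\le Z_y(\Phi_M)\le N+2^n(1-y)^{\epsilon n}.$$
Taking $y$ close to 1 shows that $N\ge e^{nF_1(\alpha')-o(n)}$ with high probability. In particular $N\ge1$, so $N\ge2^{\#\text{isolated variables}}$. The left inequality, with $\epsilon\to0$, now gives $F_1(\alpha')\ge e^{-k\alpha'}\log2>0$.

Finally, make one variable of each violated clause wild, and pad the wild set to size $r$. This shows $N_r(\Phi_M)\ge2^{-r}N$. Insert this in (7.3) and let $\epsilon\to0$. $\square$

## 8. Large $k$: proof of Theorem 2

Let $k$ be large and assume $a:=\alpha2^{-k}\le\log2$. All constants in this section are absolute. Write
$$h=\log\frac x{1-x},\qquad P=x_1\cdots x_{k-1},\qquad u=-\log(1-P).$$
Under $T\pi$, the variable $h$ is compound Poisson with rate $d$ and symmetric jumps $\pm u$. Its variance is $d\,\mathbb Eu^2$.

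### The fixed point

Let $\pi=T\pi\in\mathcal M$ and $\sigma^2=\mathbb Eh^2$, which is finite by Lemma 5. We first show that $\sigma<1$.

The characteristic function of $h$ is at least $e^{-s^2\sigma^2/2}$. The function $(1-|h|/w)_+$ has a nonnegative Fourier transform. Comparison with a Gaussian therefore gives $\mathbb P(|h|\le w)\ge c\min(1,w/\sigma)$.

Suppose $\sigma\ge1$. For $w\ge2$, the event $u>w$ forces $h>w/2$ for all $k-1$ inputs. Together with Chebyshev's inequality, this gives
$$\mathbb E[u^2;u>2]\le2^{1-k}\int_0^\infty2w\,\mathbb P(|h|>w/2)^{k-1}\,dw\le C2^{-k}\sigma^2/k^2 .$$
Also $q_2=\frac12-\mathbb Ex(1-x)\le\frac12-c/\sigma$. Hence $\mathbb E[u^2;u\le2]\le Cq_2^{k-1}\le C2^{-k}\sigma^2/k^2$. So $\sigma^2=d\,\mathbb Eu^2\le C\sigma^2/k$, a contradiction.

Now consider all symmetric laws with $\mathbb Eh^2\le1$. They satisfy $q_2\le\frac14+\frac1{16}\mathbb Eh^2\le\frac5{16}$. We have the elementary bounds
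$$u\le-\log(1-x_1)\prod_{i>1}x_i,\qquad\Bigl|\frac{\partial u}{\partial h_1}\Bigr|\le\prod_{i>1}x_i,\qquad\cosh2u-1\le2e^{2h_1}\prod_{i>1}x_i^2 .$$
The first shows that the output has $\mathbb Eh^2\le Cdq_2^{k-2}=o(1/k)$, so $T$ preserves this class. The second shows that $T$ contracts the $L^2$-Wasserstein distance between laws of $h$, because $dk^2(5/16)^{k-2}<1$. The third shows that $T$ preserves the bound $\mathbb Ee^{2h}\le2$.

Thus $T$ has a unique fixed point in $\mathcal M$, namely $\pi=\lim T^\ell\delta_{1/2}$, and $\mathbb E(1-x)^{-2}\le6$. Applying the first bound once more gives $\sigma^2=O(d4^{-k})$. By symmetry,
$$q_1=\tfrac12,\qquad q_2=\tfrac14+O(k2^{-k}),\qquad q_3=\tfrac18+O(k2^{-k}),\qquad\mathbb E\frac{P^3}{1-P}=O(8^{-k}).$$

We have $A=2\sqrt{A^+A^-}\cosh(h/2)$, where $h$ belongs to the output. Up to errors $O(\alpha k^3 8^{-k})$, Taylor expansion gives
$$\tfrac d2\,\mathbb Eu=d(2^{-k}+4^{-k}),\qquad\mathbb E\log\cosh\tfrac h2=\tfrac d2\,4^{-k},\qquad-\alpha(k-1)\mathbb E\log\psi=\alpha(k-1)\bigl(2^{-k}+\tfrac124^{-k}\bigr).$$
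For the middle term we used $\mathbb Eh^4=3\sigma^4+d\,\mathbb Eu^4$. Therefore
$$B(\pi)=\log2-a\bigl(1+2^{-k-1}+O(k^34^{-k})\bigr).\tag{8.1}$$

By Lemma 4(b), only $\pi$ can minimise $B$. By Proposition 11, it does so whenever $\alpha<\alpha_{\rm sat}$. Moreover, $\alpha_{\rm sat}=2^k\log2-\frac{1+\log2}2+o_k(1)$ by [14], and $\frac{1+\log2}2<\frac32\log2$. It remains to determine the sign of $\Sigma$.

### A formula for the complexity

Let $\mathfrak h$ be the binary entropy function. For a refinement $\rho$ of $\pi$, put $H=\mathbb E[(A/\bar A)\,\mathfrak h(f)]$. We have $A\log A=A\,\mathfrak h(f)+\sum_\pm A^\pm\log A^\pm$. By (3.1),
$$\mathbb E\sum_\pm\frac{A^\pm\log A^\pm}{\bar A}=d\,\mathbb E\frac{\bar x_0(1-P)\log(1-P)}{1-\bar x_0\bar P},$$
where $\bar x_0\sim\pi$ is independent of the other inputs. Expanding with (4.1), and using $\sum_{p\ge2}\frac1{p(p-1)}=1$, we obtain
$$\Sigma(\rho)=B(\pi)-H+\alpha\sum_{i\ge0,\,p\ge2}\frac{D(q_{i+1},\,\mathbb E\bar x^ix^p)}{p(p-1)}.\tag{8.2}$$
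Fix a small $\varepsilon>0$.

### Instability for $\alpha\ge2^k\log2-\frac32\log2+\varepsilon$

Take the refinement with $x\in\{0,1\}$. Then the double sum in (8.2) vanishes. By Jensen's inequality,
$$H=2\log2\cdot\mathbb E\frac{\bar A^+\bar A^-}{\bar A}\ge\log2\cdot\exp\bigl(-\tfrac d2\mathbb E\bar u-\tfrac18\sigma^2\bigr)\ge(1-o(1))\,2^{-k}\log2 .$$
By (8.1), $B(\pi)\le2^{-k}(\log2-\varepsilon+o(1))$. Hence $\Sigma<0$.

### Stability for $\alpha\le2^k\log2-\frac32\log2-\varepsilon$

Let $\rho$ be any refinement of $\pi$. Put $w_p=(2\mathbb Ex^p)^{k-1}\in[0,1]$, which is nonincreasing in $p$.

**Case 1: $w_2\le k^{-5}$.** Put $V=\mathbb E(x-\bar x)^2$ and $Q=\mathbb Ex^2\ge\frac14$. Condition on the star and all $\bar x$'s. Give a spin $s=\pm$ and the refined inputs the joint density $A^s/\bar A$.

Given $s$, the input vectors $Y_e$ of the clauses are independent. The density of $Y_e$ is $(1-P_e)/(1-\bar P_e)$ for one value of $s$, and 1 for the other. By (3.1), the relative entropies of the individual $Y_e$ sum to $dI_{k-1}$ in expectation. The chain rule gives
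$$\Sigma=\alpha\Gamma-\mathbb E\sum_e\mathrm{MI}\bigl(Y_e;(Y_{e'})_{e'<e}\bigr),$$
where MI denotes mutual information.

For an observation $Y$ with conditional densities $\mu_\pm$, put $\mathsf H(Y)=\int(\sqrt{\mu_+}-\sqrt{\mu_-})^2$. Let $Y$ and $Y'$ be conditionally independent given $s$, and let $\mathbb P(s=+)=\theta$. The $\chi^2$-divergence of their joint law from the product of its marginals is $\lambda(Y)\lambda(Y')$, where
$$\lambda(Y)=\theta(1-\theta)\int\frac{(\mu_+-\mu_-)^2}{\theta\mu_++(1-\theta)\mu_-}\le\mathsf H(Y)$$
by Cauchy–Schwarz. So $\mathrm{MI}(Y;Y')\le\mathsf H(Y)\mathsf H(Y')$. Since $\mathsf H$ is subadditive over conditionally independent observations,
$$\Sigma\ge\alpha\Gamma-\tfrac12\bigl(d\,\mathbb E\mathsf H(Y_1)\bigr)^2 .$$
The Efron–Stein inequality and $\mathbb E(1-\bar x)^{-2}\le6$ give
$$\mathbb E\mathsf H(Y_1)\le\mathbb E\frac{(P-\bar P)^2}{(1-\bar P)^2}\le6kVQ^{k-3}.$$
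By Lemma 6, $\Sigma\ge\alpha V^2Q^{k-2}(1-Ck^4w_2)\ge0$.

**Case 2: $w_2>k^{-5}$.** Write $\sqrt{1-P}=1-\frac P2-\frac12\sum_{p\ge2}c_pP^p$. Here $c_p>0$, $\sum c_p=1$, $c_2=\frac14$ and $c_p=O(p^{-3/2})$. Put $w=\sum c_pw_p$, so that $w\ge w_2/4$.

Use the standard bound $\mathfrak h(f)\le2\log2\cdot\sqrt{f(1-f)}$, together with $\bar A\ge2\sqrt{\bar A^+\bar A^-}$. This gives $H\le e^{-\Lambda}\log2$, where
$$\Lambda=d\,\mathbb E\Bigl[1-\sqrt{\tfrac{1-P}{1-\bar P}}\Bigr]\ge d\,\mathbb E\bigl[\sqrt{1-\bar P}-\sqrt{1-P}\bigr]\ge ak(w-C2^{-k}).$$
The first inequality holds because the conditional mean of the second bracket is nonnegative.

Let $\varphi(v)=1-v+v\log v$. This function is decreasing on $[0,1]$ and is at least $(1-v)^2/2$. Using $1-v\le-\log v$, we get $D(\frac12,\mathbb Ex^p)\ge2^{-k}\varphi(w_p)$. So the terms with $i=0$ in (8.2) contribute at least $a\Pi$, where
$$\Pi=\sum_{p\ge2}\frac{\varphi(w_p)}{p(p-1)}\ge\max\bigl\{\varphi(w_2),\;c(1-w)^3\bigr\}.$$
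The cubic bound is Hölder's inequality with $p^{-3/2}=p^{-2/3}p^{-5/6}$. Combining these estimates with (8.1),
$$\Sigma\ge\log2\cdot\bigl(1-e^{-ak(w-C2^{-k})}\bigr)-a\bigl(1+2^{-k-1}+Ck^34^{-k}-\Pi\bigr).$$

For fixed $w$ and $\Pi$, the right side is concave in $a$ and vanishes at $a=0$. So it suffices to check $a=\log2-2^{-k}(\frac32\log2+\varepsilon)$. There the right side is at least
$$2^{-k}\bigl(\log2+\varepsilon-o(1)\bigr)+\log2\cdot\Bigl[(1-Ck2^{-k})\,\Pi-(1+Ck2^{-k})\,2^{-kw}\Bigr].$$
Let $K_0$ be a large constant. There are three ranges of $w$.

- If $w\ge1-k^{-2}$, then $2^{-kw}=(1+o(1))2^{-k}$. The first term makes the total positive.
- If $K_0/k\le w<1-k^{-2}$, then $\Pi\ge c(1-w)^3\ge2\cdot2^{-kw}$. The bracket is positive.
- If $w<K_0/k$, then $k^{-5}<w_2<4K_0/k$. So $\Pi\ge1-w_2(1+5\log k)$, while $2^{-kw}\le1-c'kw_2$. The bracket is again positive.

Thus $\Sigma\ge0$ for every refinement, and $\alpha$ is stable. Since $\varepsilon$ was arbitrary, this gives the asymptotics of $\alpha_{\rm cond}$. Theorem 1 then gives the formula for $n^{-1}\log Z$. $\square$
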